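# Quintic fields and automorphic forms on the double cover of $E_8$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct genuine automorphic forms on the double cover of split $E_8$ whose Fourier coefficients, indexed by quintic rings, give the size of the $2$-torsion in the class group of every quintic field. The forms come from an Eisenstein series induced from the theta representation of a Levi subgroup of type $D_6$. We prove that these Fourier coefficients of the series are finite sums of Eisenstein series on $\mathrm{SO}_5$, indexed by square roots of the inverse different.

## 1. Introduction

### 1.1. Main result

Two earlier results set the pattern for ours. By Gauss's theorem on sums of three squares, class numbers of imaginary quadratic fields occur as Fourier coefficients on the double cover of $\mathrm{SL}_2$. Leslie and Pollack [LP] found a cubic counterpart on the double cover of $G_2$. At a monic cubic defining the ring of integers of a totally real field $E$, their form has coefficient $0$ or $\pm24|\mathrm{Cl}_E^+[2]|$.

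The characters of a unipotent radical parametrize cubic rings in $G_2$, quartic rings in $F_4$, and quintic rings in $E_8$ [WY], [Bh]. We treat the last case.

Let $G$ be split $E_8$ over $\mathbf Q$, and let $P=LU$ be the standard parabolic with $L$ of type $A_3+A_4$. Each $A\in\mathbf Z^4\otimes\wedge^2\mathbf Z^5$ defines a character $\psi_A$ of $U(\mathbf Q)\backslash U(\mathbf A)$ and a quintic ring $R(A)$. Every quintic ring occurs. A monic quintic $f$ gives an explicit $A_f$ with $R(A_f)=\mathbf Z[y]/(f)$; see Section 2.2.

Fix one separable monic real quintic $f_\infty$ of each signature. If $\mathrm{disc}A\ne0$, choose $g_A\in L(\mathbf R)$ with $g_AA_{f_\infty}=A$, and lift it to the double cover $\widetilde G$. For a genuine automorphic form $\Theta$, put
$$a_\Theta(A)=\delta_P(g_A)^{-1/2}\int_{U(\mathbf Q)\backslash U(\mathbf A)}\Theta(ug_A)\psi_A(u)^{-1}\,du.$$

**Theorem 1.1.1.** *There are finitely many genuine automorphic forms $\Theta_1,\dots,\Theta_n$ on $\widetilde G(\mathbf A)$ with the following property. Let $E$ be any quintic field, let $R(A)=\mathcal O_E$, and choose any $g_A$. Then:*

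1. *for each $j$, either $a_{\Theta_j}(A)=0$ or $|a_{\Theta_j}(A)|=|\mathrm{Cl}_E[2]|$;*
2. *the second alternative holds for at least one $j$.*

For monogenic fields one form suffices, and it can be made to give the narrow class group.

**Theorem 1.1.2.** *There is a genuine automorphic form $\Theta$ on $\widetilde G(\mathbf A)$ such that*
$$|a_\Theta(A_f)|=|\mathrm{Cl}_E^+[2]|$$
*whenever $\mathbf Z[y]/(f)$ is the ring of integers of a quintic field $E$. Here $g_{A_f}$ is chosen to match the real roots of $f_\infty$ and $f$ in increasing order.*

Automorphic forms in this paper are smooth, of uniform moderate growth, and finite under the center of the enveloping algebra. We do not require $K_\infty$-finiteness. The level of our forms is independent of $E$, but we do not compute it. We also do not determine whether they generate irreducible representations.

### 1.2. Extended introduction

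We now describe the construction and the main steps of the proof.

**The Eisenstein series.** Jiang and Rallis [JR] found the zeta functions of cubic fields in the Fourier coefficients of a degenerate Eisenstein series on $G_2$. Such coefficients are Euler products. The coefficients of [LP] are not, and they are computed by restricting the minimal representation of $\widetilde F_4$. For $E_8$ there is no larger exceptional group to restrict from.

We use instead the two-parameter Eisenstein series $\mathcal E(z)$ induced from the theta representation of Loke and Savin [LS] on the Levi subgroup of type $D_6$.

**Theorem 1.2.1.** *For the sections of Section 5.2, which are spherical outside a fixed finite set $S$, each nonzero coefficient at a maximal order $R(A)=\mathcal O_E$ has the form*
$$a_{\mathcal E(z)}(A)=\zeta_A\,D^S(z)\sum_\mu\pm\,\mathcal E_\mu(z).$$
*Here $|\zeta_A|=1$, and $D^S(z)$ is an Euler product independent of $A$. The sum is finite and runs over classes $\mu\in E^\times/E^{\times2}$ with $\mu I^2=\mathfrak d_E^{-1}$ for some fractional ideal $I$. Each $\mathcal E_\mu(z)$ is a value of a Borel Eisenstein series on split $\mathrm{SO}_5$.*

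The leading residue of an Eisenstein series on $\mathrm{SO}_5$ is constant. So a Laurent coefficient of $\mathcal E(z)$ counts the classes $\mu$, with signs.

**Quadric cones.** The element $A$ defines five points in $\mathbf P^3$. The coefficient unfolds to a sum over quadric cones through these points, each with a tangent plane. We show that such pairs are the isotropic flags in the quadratic spaces $(E,\mathrm{tr}\,\mu x^2)$. This is how $\mathrm{SO}_5$ appears, even though the stabilizer of $A$ is finite.

**The unramified computation.** Each term is a product of local integrals in $97$ variables. The two root $\mathrm{SL}_2$'s of $\mathrm{SO}_5$ become actual symmetries inside the Levi subgroups $E_7$ and $D_7$, and each gives a functional equation. Determining a local factor by functional equations follows Casselman–Shalika [CS] and Chinta–Gunnells [CG]. As in [BK], we read the equations as invariance under Fourier transforms. The $p$-adic uncertainty principle then evaluates the integral, including at primes that ramify in $E$.

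**Signs.** To rule out cancellation between different $\mu$, we trivialize a $\mathcal K_2/2$-torsor on a space of self-adjoint operators. The remaining ambiguity is removed by Hecke's theorem that the different is a square in the class group.

## 2. Group theory

In this section we relate $\mathrm{SO}_5$ to $E_8$ and lift the relation to the double cover.

### 2.1. Conventions

Number the simple roots as in Bourbaki, identify weights with coweights, and write $\varpi_j$ for the fundamental weights. Grade $\mathfrak g$ by $\varpi_5$. This defines $P=LU$, and $L'=[L,L]$ is $\mathrm{SL}_4\times\mathrm{SL}_5$. The invariant form and the standard additive character attach to $A\in\mathfrak g_{-1}$ the character $\psi_A$.

Let $\beta_0$ and $\lambda_0$ be lowest weight vectors in the representations with highest weights $\varpi_8$ and $\varpi_1$. They generate $L$-modules $V_4$ and $V_5$, and $\mathfrak g_{-1}=V_4\otimes\wedge^2V_5$ as an $L'$-module. The inner products of $\varpi_5$ with $\varpi_1,\varpi_5,\varpi_8$ are $8,20,5$. Hence
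$$\delta_P=|\varpi_5|^{11},\qquad \det(g|V_4)=\varpi_5(g)^{-1},\qquad \mathrm{disc}(gA)=\varpi_5(g)^{-2}\mathrm{disc}A,\tag{2.1}$$
and the quadric $q_\lambda=\frac12A\wedge A\wedge\lambda\in\mathrm{Sym}^2V_4$ is $L$-equivariant in $(A,\lambda)$.

We use the following from [WY], [Bh], [Ca]. When the quadrics $q_\lambda$ cut out a finite scheme, that scheme is $\mathrm{Spec}\,R(A)$. The elements of nonzero discriminant form one geometric orbit, whose stabilizer is the group $S_5$ permuting the five points. Over $\mathbf Z_p$, the elements with a given maximal ring form one $L(\mathbf Z_p)$-orbit.

Let $Q=MN$ be the standard parabolic with $M$ of type $D_6$, on the nodes $2,\dots,7$, and let $\bar Q=M\bar N$ be its opposite. For $i\in\{1,8\}$, let $G_i$ be the Levi obtained by adding node $i$. Thus $G_1$ has type $E_7$ and $G_8$ has type $D_7$. Put $U_M=U\cap M$ and $U_i=U\cap G_i$.

The projection $\mathfrak g_{-1}\to\mathfrak m_{-1}$ is reduction modulo $\beta_0$ and $\lambda_0$. An element of $\mathfrak m_{-1}$ is therefore a linear map from a $3$-dimensional space to the $6$-dimensional quadratic space $\wedge^2(V_5/\lambda_0)$. Its *Gram form* is the pullback of the quadratic form.

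Call a nilpotent element of $\mathfrak m$ *small* if it lies in the closure of the orbit $(3,2^4,1)$, of type $4A_1$. Small elements satisfy $(\mathrm{ad}\,w)^4=0$. Small elements of $\mathfrak m_{-1}$ have Gram form of rank at most one.

The double cover comes from a central extension of $G$ by the Zariski sheaf $\mathcal K_2$ [BD]. We push it out to $\mathcal K=\mathcal K_2/2$. This extension splits over unipotent subgroups and over every $\mathrm{SL}_2$ of even Dynkin index. On smooth varieties $\mathcal K$ has a Gersten resolution and homotopy invariant cohomology [Ro]. In particular its sections extend across codimension two, and are constant on affine spaces and on $\mathrm{SL}_2$.

Finally, $S$ is a finite set of places containing $\infty,2,3$. We enlarge it finitely many times, always independently of the quintic field.

### 2.2. Quadric cones and isotropic flags

Identify $V_4$ with the polynomials in $y$ of degree at most $3$, with basis $y_j=y^j$. For $f=y^5+a_4y^4+\dots+a_0$, let $A_f$ be the alternating matrix with upper triangle
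$$\begin{pmatrix}0&0&y_0&y_1&y_2\\&0&y_1&y_2&y_3\\&&0&a_2y_0+a_3y_1+a_4y_2+y_3&-a_1y_0\\&&&0&a_0y_0\\&&&&0\end{pmatrix}.$$
Three of its Pfaffians define the twisted cubic. The other two restrict there to $f$ and $yf$. So they cut out $Z_f=\{f=0\}$, and $\lambda\mapsto q_\lambda$ identifies $V_5$ with the quadrics whose restriction to the twisted cubic is divisible by $f$.

Let $V$ be the split $5$-dimensional quadratic space of determinant one. Fix a basis $\xi,\eta$ of an isotropic plane. Put $H=\mathrm{SO}(V)$, and let $B=\mathbb TN_H$ be the Borel subgroup fixing the flag. We write $t=(a,b)\in\mathbb T$ when $t\xi=a\xi$ and $t\eta=b\eta$.

Let $J$ be the space of self-adjoint operators on $V$, with the action $T^h=h^{-1}Th$. For $T\in J$ with characteristic polynomial $f$, put $A_T=A_f$ and
$$\beta=\langle\xi,\mathrm{adj}(y-T)\xi\rangle,\quad \ell=\langle\xi,\mathrm{adj}(y-T)\eta\rangle,\quad \beta'=\langle\eta,\mathrm{adj}(y-T)\eta\rangle.$$
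These lie in $V_4$ because the plane is isotropic. The $2\times2$ minors of the adjugate are divisible by $f$. So there is a unique $\lambda=\lambda(T)\in V_5$, polynomial in $T$, with
$$q_\lambda=\ell^2-\beta\beta'\quad\text{in }\mathrm{Sym}^2V_4.$$
Let $w(T)$ be the reduction of $A_T$ modulo $\beta$ and $\lambda$. Its Gram form is $\ell^2$. Define three open subsets of $J$:

- $Y$, where $\beta\wedge\ell\ne0$ and $w(T)$ is injective;
- $Y_1$, where $\xi$ is a cyclic vector, or equivalently $\beta$ is prime to $f$;
- $Y_8$, where $\beta,\ell,\beta'$ are independent and have no common zero on $Z_f$.

**Lemma 2.2.1.**

1. *Both $Y_1$ and $Y_8$ lie in $Y$. Whenever $\beta,\lambda\neq0$, the map $w(T)$ has rank at least two.*
2. *The complement of $Y_1$ is an irreducible hypersurface. The complement of $Y_8$ has codimension at least two. The locus $\beta\wedge\ell=0$ has codimension at least three.*

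*Proof.* Suppose $w(T)$ kills a point $x$ of the plane $\beta=0$. Then $A_T(x)\wedge\lambda=0$. So $A_T(x)$ is decomposable, which means $x\in Z_f$, and $x$ is a singular point of $q_\lambda$. This cannot happen on $Y_1$ or $Y_8$. It cannot happen along a line, since $Z_f$ is finite. Also, $\ell=c\beta$ makes $\eta-c\xi$ orthogonal to all $T^k\xi$, which is impossible on $Y_1$. This proves (1).

The vector $\xi$ fails to be cyclic exactly when it is orthogonal to an eigenvector $e$. The pairs $(T,[e])$ form a vector bundle over $\mathbf P(\xi^\perp)$, which gives irreducibility.

Fix nonzero $v,v'$ in the isotropic plane. We claim that the equations $\langle v,T^kv'\rangle=0$, for $1\le k\le4$, define a cone of codimension four. In a generic orthonormal basis, no proper nonempty subsum of $\sum v_jv_j'$ vanishes. By Vandermonde's determinant, a diagonal solution is then scalar. So the cone meets the $4$-dimensional space of traceless diagonal matrices only at $0$, proving the claim.

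A linear relation among $\beta,\ell,\beta'$ has the form $\langle v,\mathrm{adj}(y-T)v'\rangle=0$. The pair $([v],[v'])$ has two parameters, or one if the relation involves only $\beta$ and $\ell$. This gives codimensions two and three. A common zero on $Z_f$ requires an eigenspace of dimension at least two, or an eigenvector orthogonal to $\xi$ and $\eta$. Each has codimension two. ∎

**Proposition 2.2.2.** *Let $k$ have characteristic zero and fix $f\in k[y]$. The map $T\mapsto([\beta],[\lambda])$ is a bijection from the $B(k)$-orbits on operators in $Y_1(k)$ with characteristic polynomial $f$ onto the $k$-points of $\mathbf P(V_4)\times\mathbf P(V_5)$ for which $\beta$ is prime to $f$ and $q_\lambda$ has rank at most one on the plane $\beta=0$.*

*Proof.* Given such a point, rescale $\lambda$ and write $q_\lambda=\ell^2-\beta\beta'$. We have $\beta\wedge\ell\neq0$. Otherwise we could take $\ell=0$, and then $f\mid\beta'$ would force $q_\lambda=0$.

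On $k[y]/(f)$, let $\langle v,v'\rangle$ be the coefficient of $y^4$ in $\beta vv'\bmod f$. Let $T$ be multiplication by $y$. Then $\langle v,\mathrm{adj}(y-T)v'\rangle$ is the reduction of $\beta vv'$ modulo $f$. So $\xi=1$ and $\eta=\ell/\beta$ span an isotropic plane and return $\beta,\ell,\beta'$.

Scale these three polynomials by a common factor so that the form has square determinant. By Witt's theorem the result is isometric to $(V,\xi,\eta)$. The remaining choices amount to $(\xi,\eta)\mapsto(a\xi,b\eta+c\xi)$ and to the choice of isometry, that is, to the action of $B(k)$. ∎

The inverse just constructed is continuous over a local field.

### 2.3. Lifting to the cover

Fix $T_0\in Y(\mathbf Q)$. Move $(\beta,\lambda,w)(T_0)$ by $L'(\mathbf Q)$ to a triple $(\beta_0,\lambda_0,w_0)$. In a suitable basis $u_j$ and hyperbolic basis $e_j,e_j^*$,
$$w_0=u_1\otimes e_1+u_2\otimes e_2+u_3\otimes(e_3+e_3^*).$$
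This is a sum of four orthogonal root vectors, regular in a Levi subalgebra of type $4A_1$.

Let $R$ be the stabilizer of $w_0$ in $\bar Q\cap L$. The group $M\cap L$ acts through $(\mathrm{GL}_3\times\mathrm{SO}_6)/\pm1$ with connected kernel. The normal form then shows:

- $R$ is connected and has a normal subgroup $R_0=\mathrm{SL}_2\ltimes(\text{unipotent})$.
- $R/R_0$ is a split torus, and $(\varpi_1,\varpi_5,\varpi_8)$ is an isogeny from it to $\mathbf G_m^3$.
- $R_0$ is the identity component of the stabilizer of $(\beta_0,\lambda_0,w_0)$ in $L'$.

The $\mathrm{SL}_2$ acts on the planes $\langle u_1,u_2\rangle$ and $\langle e_1,e_2\rangle$, so it has Dynkin index $1+1$. Hence the extension splits over $R_0$, and $R_0\backslash\widetilde L'$ is a $\mathcal K$-torsor over $R_0\backslash L'$.

By Witt's theorem, all triples $(\beta,\lambda,w)(T)$ with $T\in Y$ are geometrically conjugate under $L'$. By Lemma 2.2.1, $Y$ is geometrically simply connected. So there is a morphism $g:Y\to R_0\backslash L'$ over $\mathbf Q$ such that $g(T)$ carries the triple of $T$ to $(\beta_0,\lambda_0,w_0)$.

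**Proposition 2.3.1.** *The morphism $g$ lifts to $\tilde g:Y\to R_0\backslash\widetilde L'$.*

*Proof.* We have $H^1(J,\mathcal K)=0$. By the Gersten resolution, a $\mathcal K$-torsor on $Y$ is therefore trivial if its residue in $\mathbf Z/2$ vanishes at each codimension two point of $J\setminus Y$. The residue can be computed on the punctured spectrum of the strict henselization $\mathcal O$ at that point.

By Lemma 2.2.1, at the closed point $\beta\wedge\ell\neq0$ and $w$ has rank two. So an element of $L'(\mathcal O)$ carries the triple to
$$\bigl(\beta_0,\ \lambda_0,\ u_1\otimes e_1+u_2\otimes v+u_3\otimes(e_3+e_3^*)\bigr).$$
Here $v$ is an isotropic vector in the ternary space orthogonal to $e_1,e_1^*,e_3+e_3^*$, and it vanishes only at the closed point.

Identify this ternary space with $\mathrm{Sym}^2$ of a plane. Since $\mathcal O$ is factorial and its units are squares, $v=s^2$ for some $s\in\mathcal O^2$. Thus, up to a constant deck transformation, $g$ factors on the punctured spectrum through an orbit $\mathbf A^2\setminus0$ of $\mathrm{Spin}_3\subset\mathrm{Spin}_6=\mathrm{SL}_4$. This $\mathrm{Spin}_3$ has Dynkin index two, and the stabilizer is unipotent. So the torsor is trivial on the orbit, and the residue vanishes. ∎

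Fix such a lift. By the Hilbert symbol, $T\in Y(\mathbf Q_v)$ gives an element $\tilde g(T)$ of the local double cover, defined modulo $R_0(\mathbf Q_v)$ and continuous in $T$. For rational $T$, these form the canonical lift of a rational element. After enlarging $S$, the element $\tilde g(T)$ lies in the standard lift $K_p$ of $G(\mathbf Z_p)$ whenever $p\notin S$ and $T\in Y(\mathbf Z_p)$.

For $t=(a,b)$ and $n\in N_H$, passing to $T^{tn}$ multiplies $\beta$ by $a^2$ and $\lambda$ by $(ab)^2$. Sections of $\mathcal K$ on $Y\times B$ come from $\mathbb T$. It follows that
$$\tilde g(T^{tn})=\tau(t)\tilde g(T),\qquad(\varpi_1,\varpi_5,\varpi_8)(\tau(t))=((ab)^2,1,a^2),\tag{2.2}$$
for a homomorphism $\tau:\mathbb T\to\widetilde R/R_0$ independent of $T$.

### 2.4. Two copies of $\mathrm{SL}_2$

Let $\iota_1,\iota_8:\mathrm{SL}_2\to H$ be the simple root homomorphisms fixing $\xi$ and $\xi\wedge\eta$ respectively. The image of $\iota_i$ preserves $Y_i$. For $T\in Y_i$, let $w_T$ be the projection of $g(T)A_T$ to $\mathrm{Lie}\,G_i$.

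For $i=1$, the element $w_T$ is a net of alternating forms with no decomposable member. Such nets form the open orbit in $3\otimes\wedge^25$, whose stabilizer contains a $\mathrm{PGL}_2$ acting irreducibly on both spaces [SK]. The nilpotent orbit is $A_3+A_2+A_1$. It has dimension $100$, and its Dynkin grading is twice ours [CM].

For $i=8$, the element $w_T$ is an injection of a $4$-dimensional space into the $6$-dimensional one, with Gram form of rank three. The orbit is $(3^3,2^2,1)$, of dimension $58$.

Put $\nu_1=\varpi_1-\varpi_8$ and $\nu_8=2\varpi_8-\varpi_1$. The character $\nu_i$ of $M$ is trivial on the center of $G_i$.

**Lemma 2.4.1.** *Let $T,T'\in Y_i(k)$, with $k$ of characteristic zero.*

1. *There is a homomorphism $\varphi_T:\mathrm{SL}_2\to L'\cap G_i$ that fixes $w_T$, lifts to the cover, and satisfies $\tilde g(T^{\iota_i(\sigma)})=\varphi_T(\sigma)^{-1}\tilde g(T)$.*
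2. *The pairs $(w_T,\varphi_T)$ and $(w_{T'},\varphi_{T'})$ are conjugate under some $r\in(R\cap G_i)(k)$ with $\nu_i(r)=1$.*

*Proof.* Suppose $i=1$. By Proposition 2.2.2, the lines $[\lambda(T^{\iota_1(\sigma)})]$ are exactly those for which $q_\lambda$ has rank at most one on $\beta=0$. They form a $\mathrm{PGL}_2$-stable curve in $\mathbf P(V_5)$, so they form the rational normal quartic. The vector $\lambda(T^{\iota_1(\sigma)})$ is quartic in the first column of $\sigma$. This identifies $V_5$ with $\mathrm{Sym}^4$ and defines $\varphi_T$.

Suppose $i=8$. Let $\mathrm{SL}_2$ act on the span of $\beta,\ell,\beta'$ by $\mathrm{Sym}^2$, and trivially on a complement. This preserves $q_\lambda$. Transport the action through $A_T$ to a ternary subspace of the $6$-dimensional space, and extend it trivially on the orthogonal complement.

The Dynkin indices are $4+20$ and $4+2$, so $\varphi_T$ lifts. The two sides of the identity in (1) differ by a section of $\mathcal K$ on $\mathrm{SL}_2$. That section is constant, and it is trivial at $\sigma=1$.

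For (2), the group $L\cap G_i$ is geometrically transitive on such pairs. For $i=1$ the stabilizer is the center of $G_1$. For $i=8$ it is an extension of a Borel subgroup of $\mathrm{SO}_3$ by the center of $G_8$. In both cases it is split, connected and solvable, and $\nu_i$ is trivial on it. So a rational conjugating element $r$ exists. It preserves the point of the rank one curve fixed by the Borel subgroup of $\mathrm{SL}_2$, and that point is the base point. Hence $r\in R$.

With $T$ fixed, $\nu_i(r)$ is an invertible regular function of $T'\in Y_i$. For $i=8$ it is constant by Lemma 2.2.1. For $i=1$ it is invariant under $(a,1)\in\mathbb T$, by (2.2). The complement of $Y_1$ is irreducible, and its equation $\det(\xi,T\xi,\dots,T^4\xi)$ has weight $a^5$. So the function is again constant. Its value at $T'=T$ is $1$. ∎

### 2.5. Changing the generator

Let $f$ be separable, and put $E=k[y]/(f)=k[\theta]$. An operator with characteristic polynomial $f$ identifies $V$ with $(E,\mathrm{tr}\,\mu xx')$ for a unique class $\mu=\mu(T)\in E^\times/E^{\times2}$.

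Let $r$ be a polynomial of degree at most four such that $r(\theta)$ also generates $E$. Write $f_r$ for the characteristic polynomial of $r(\theta)$, and put $\delta=f_r'(r(\theta))/f'(\theta)$. There is a unique $\gamma=\gamma(f,r)\in L$ that carries $A_f$ to $A_{f_r}$ and matches the five points accordingly.

**Proposition 2.5.1.** *There is $\epsilon\in\{0,1\}$ with the following property. Given $(f,r)$ over $\mathbf Q_v$ and a lift $\tilde\gamma$, there is $\tilde\varrho\in\widetilde R(\mathbf Q_v)$ with $(\varpi_1,\varpi_5,\varpi_8)(\varrho)=(1,\varpi_5(\gamma),1)$ such that*
$$\tilde g(r(T))\,\tilde\gamma=(\mu(T),\delta)_E^\epsilon\;\tilde\varrho\,\tilde g(T)$$
*for all $T\in Y(\mathbf Q_v)$ with characteristic polynomial $f$. Here $(\ ,\ )_E$ is the Hilbert symbol of $E$.*

*Proof.* Let $\mathcal B$ be the variety of pairs $(f,r)$. It is open in an affine space.

The map $v\mapsto v(\theta)/f'(\theta)$ identifies $V_4$ with the trace zero part of $E$. It sends $\beta,\ell,\beta'$ to $\mu\xi^2,\mu\xi\eta,\mu\eta^2$, which do not depend on the generator. Comparing the two generators gives an automorphism of $V_4$. It matches the five points, so it is a scalar multiple of $\gamma$. The square of its determinant is $\mathrm{disc}f_r/\mathrm{disc}f$. By (2.1) the scalar is a root of unity, and it is $1$ because $\mathcal B$ is connected.

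Thus $\gamma$ carries the triple of $T$ to that of $r(T)$. So $\varrho=g(r(T))\gamma g(T)^{-1}$ lies in $R/R_0$ and has the stated characters. The operators with characteristic polynomial $f$ form a connected variety $H/\Gamma$, where $\Gamma$ is the norm one part of $\mathrm{Res}_{E/k}\mu_2$. Hence $\varrho$ does not depend on $T$.

Choose lifts of $\gamma$ and $\varrho$ locally on $\mathcal B$. The discrepancy between $\tilde g(r(T))\tilde\gamma$ and $\tilde\varrho\tilde g(T)$ is a section of $\mathcal K$, and so a $2$-torsion Brauer class. It extends across the complement of $Y$. The family $H/\Gamma$ has the section $\mu=1/f'(\theta)$. Normalize the class to vanish there. It is then independent of the lifts and is defined over all of $\mathcal B$.

The restriction of the class to geometric fibers is locally constant and vanishes at $r=y$, so it is zero. Each geometric fiber has only constant units. Its Picard group is $\hat\Gamma$, because the preimage of $\Gamma$ in $\mathrm{Spin}_5$ is extraspecial. By the Leray spectral sequence, the class is the cup product of the torsor $H\to H/\Gamma$ with some $u\in H^1(\mathcal B,\hat\Gamma)$.

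Let $\mathcal B'\to\mathcal B$ be the cover obtained by choosing a root $\theta$. It has odd degree, so $H^1(\mathcal B,\hat\Gamma)=H^1(\mathcal B',\mu_2)/H^1(\mathcal B,\mu_2)$. The variety $\mathcal B'$ is the complement in an affine space of four irreducible hypersurfaces. Their equations are
$$f'(\theta),\qquad \mathrm{disc}f/f'(\theta)^2,\qquad \delta,\qquad (\mathrm{disc}f_r/\mathrm{disc}f)^{1/2}/\delta.$$
So the quotient is generated by $f'(\theta)$ and $\delta$. Restricting to $r=y$ shows that $u=\delta^\epsilon$. The cup product is the stated Hilbert symbol, up to a factor independent of $T$, which we absorb in $\tilde\varrho$. ∎

## 3. Theta representations and Jacquet modules

In this section we define the local integrals and prove their functional equations.

### 3.1. Review of theta representations

Let $p\notin S$. We label a genuine unramified principal series by twice its exponent, measured against the roots of the inducing Borel subgroup. We use the following results.

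**(T1)** Genuine Iwahori-spherical representations of a Levi subgroup of $\widetilde G(\mathbf Q_p)$ correspond to those of the linear group. The correspondence respects parabolic induction and these labels [Sa]. The *theta representation* corresponds to the trivial representation. Its Jacquet modules are theta representations twisted by positive characters.

**(T2)** For large $p$, the geometric wave front set of the theta representation is the closure of $(3,2^4,1)$ in type $D_6$. It has dimension $48$ in type $D_7$ and $40$ in type $E_6$. The same orbit bounds the Kawanaka wave front set of the depth zero part at a hyperspecial vertex. See [KOW, Theorems 1.1 and 2.22], with the orbits listed in [GLT].

**(T3)** A degenerate Whittaker module for a nilpotent element is a quotient of the generalized Whittaker module, and it vanishes outside the wave front set [MW1], [Pa], [GGS1]. For a maximal orbit in the wave front set the two modules are isomorphic. Globally, nonvanishing for a maximal orbit does not depend on the Whittaker pair [GGS2].

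The quotient assertion in (T3) is proved by root exchange in unipotent groups. That proof applies equally over a finite field of large characteristic.

Let $\vartheta=\otimes\vartheta_v$ be an irreducible summand of the constant term along $\bar N$ of the automorphic theta representation of $\widetilde G(\mathbf A)$ from [LS]. Twist it by a positive character to make it unitary. Let $\Lambda$ be its $(U_M,\psi_{w_0})$-Fourier coefficient.

**Lemma 3.1.1.** *The functional $\Lambda$ is nonzero. For $p\notin S$, the space $(\vartheta_p)_{U_M,\psi_{w_0}}$ is one-dimensional.*

*Proof.* By (T2) and (T3), we may replace this coefficient by the constant term down to a Levi subgroup of type $4A_1$, followed by a Whittaker coefficient. Globally this is nonzero, since a nonzero genuine automorphic function on $\widetilde{\mathrm{SL}}_2$ has a nonconstant Fourier coefficient.

Locally, by [Ga, Theorem 1.1], the dimension is the number of free orbits of $W(4A_1)$ on the $E_8$ lattice modulo $2$, for the $\rho$-shifted action. Freeness is four independent parity conditions. So there are $2^8/2^4=16$ such classes, and they form one orbit. ∎

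Enlarging $S$, we may write $\Lambda=\Lambda_S\otimes\bigotimes_{p\notin S}\Lambda_p$, with $\Lambda_p(v_0)=1$ on the spherical vector $v_0$.

An unramified quadratic twist of $\vartheta_p$ is isomorphic to $\vartheta_p$, since it has the same label. By uniqueness,
$$\Lambda_p(mv_0)=0\quad\text{unless }\varpi_1(m)\text{ and }\varpi_8(m)\text{ have even valuation.}\tag{3.1}$$

Uniqueness also makes $\Lambda$ an eigenfunctional for $R\cap M$ at all $p\notin S$. It is invariant under the rational points of this group. By weak approximation it is an eigenfunctional at every place. The eigencharacter is trivial on $R_0\cap M$, which lies in the commutator subgroup.

### 3.2. The Whittaker integral

For $z=(z_1,z_8)$, let $I(z)$ be the normalized induction from $\bar Q$ of $\vartheta\otimes|\varpi_1|^{-z_1/2}|\varpi_8|^{-z_8/2}$. We use this notation adelically, over $\mathbf Q_S=\prod_{v\in S}\mathbf Q_v$, and over $\mathbf Q_p$.

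If $A\in\mathfrak g_{-1}$ projects to $w_0$, and $\mathrm{Re}\,z_1,\mathrm{Re}\,z_8\gg0$, put
$$W_A(\phi)=\int_{U_M\backslash U}\Lambda(\phi(u))\psi_A(u)^{-1}du.$$
A change of variables gives $W_{rA}(r\phi)=\Xi_z(r)W_A(\phi)$ for $r\in\widetilde R$. Here $\Xi_z$ is a genuine automorphic character, trivial on $R_0$. For $T\in Y$ we may therefore define
$$W(T;\phi)=W_{g(T)A_T}(\tilde g(T)\phi).$$
By (2.2),
$$W(T^{tn};\phi)=\chi(t)\,|a|^{-z_8}|ab|^{-z_1}\,W(T;\phi),\qquad\chi=\Xi_0\circ\tau.\tag{3.2}$$

### 3.3. The Levi subgroups $E_7$ and $D_7$

Fix $p\notin S$ and put $x_i=p^{-z_i}$. Let $I_i(z)$ be the representation induced from the same data up to $\widetilde G_i$, with spherical vector $\phi_0$. Let $T\in Y_i(\mathbf Q_p)$, and write $w=w_T$ and $\varphi=\varphi_T$. Let $W^i_w$ be the analogue of $W_A$, with the integral taken over $U_M\backslash U_i$.

Every $U_i$-orbit on a flag variety of $G_i$ contains a unique parabolic $\mathfrak q'$ that is stable under the grading. Call the orbit *relevant* if $w\in\mathfrak q'$ and the image of $w$ in the Levi quotient lies in the wave front set of the inducing representation. By the Bruhat filtration and (T3), only relevant orbits contribute to the $(U_i,\psi_w)$-Jacquet module.

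**Lemma 3.3.1.** *The relevant orbits for $I_i(z)$ all lie in the open cell. There they form the single $\varphi(\mathrm{SL}_2)$-orbit $\mathbf P^1$ through the base point.*

*Proof.* The open cell was described in Lemma 2.4.1 for $i=1$. For $i=8$ its relevant points are the tangent planes to the cone $q_\lambda$. We must exclude the other cells.

Let $i=8$. The parabolics are the isotropic lines in a $14$-dimensional space graded as $4+6+4$. The open cell corresponds to the lowest piece. The only other homogeneous isotropic line killed by $w$ is the radical of the image of $w$ in the middle piece. Passing to the Levi quotient leaves the Gram form of rank three, so the image is not small.

Let $i=1$. The parabolics are the lines of minimal nilpotents in $\mathfrak e_7$. The relevant locus is closed and stable under $\mathrm{PGL}_2$. So it suffices to test lines fixed by a Borel subgroup of $\mathrm{PGL}_2$. Since $\mathrm{PGL}_2$ is principal in $L\cap G_1$, these are the highest root lines of the graded pieces.

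A relevant line is killed by $w$. This excludes positive degrees. It also excludes degree zero, where the centralizer of $w$ in $\mathfrak e_7$ is $\mathfrak{pgl}_2$. There remain the degrees $-1,-2,-3$, and the last is the open cell. The three lines have weights $4,3,2$ under the torus of $\mathrm{PGL}_2$.

The centralizer of that torus has type $A_3+A_2+A_1$, and $w$ is a sum of root vectors for a base of it. The weight spaces of weights $4,3,2$ are its modules
$$1\otimes3\otimes1,\qquad4\otimes1\otimes2,\qquad6\otimes3\otimes1.$$
A root line killed by $w$ is extremal in its module. The image of $w$ in the Levi quotient keeps those roots of the base that are orthogonal to the line. So it has type $A_3+2A_1$, $2A_2$ or $4A_1$ respectively. Only the last is small. ∎

The Bruhat filtration is defined over the ring of Laurent polynomials in the $p^{-z_j/2}$. So $W^i_w$ takes values in that ring on flat sections. By Lemmas 3.1.1 and 3.3.1, the map
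$$\phi\longmapsto\bigl(\sigma\mapsto W^i_w(\varphi(\sigma)^{-1}\phi)\bigr)\tag{3.3}$$
identifies $I_i(z)_{U_i,\psi_w}$ with a principal series of $\mathrm{SL}_2(\mathbf Q_p)$. Put
$$d_1(x)=(1-p^{-7/2}x)(1-p^{-11/2}x)(1-p^{-17/2}x),\qquad d_8(x)=1-p^{-6}x.$$

**Lemma 3.3.2.** *For every $g\in\widetilde G_i$, the value $W^i_w(g\phi_0)$ is a Laurent polynomial in $x_1,x_8$ divisible by $d_i(x_i)$.*

*Proof.* Only integral powers occur, by (3.1). It suffices to show that, at each zero of $d_i$, the representation $\pi$ generated by $\phi_0$ has no $(U_i,\psi_w)$-functional.

At $z_8=-6$, the representation $\pi$ is the theta representation of $D_7$, and $48<58$.

For $i=1$, list a label by its values on $\alpha_1,\dots,\alpha_7$. Then $I_1(z)$ lies in the principal series labelled $(z_1+\frac{15}2,-1,\dots,-1)$. We use (T1) and two facts about linear groups. For an antidominant real label, the spherical vector generates an irreducible representation. In type $A_n$, it does so for the label $(k,-1,\dots,-1)$ when $0\le k\le n$ is an integer, since nested segments are unlinked. So when a chain of nodes carries such a label, we may make the label antidominant on that chain without changing $\pi$.

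- At $z_1=-\frac{17}2$ the label is $-\rho$.
- At $z_1=-\frac{11}2$ the chain $1,3,4,5,6,7$ gives $(-1,-1,-1,0,-1,-1,-1)$.
- At $z_1=-\frac72$ the same chain gives $(-1,1,-1,-1,-1,0,-1)$. The chain $2,4$ then gives $(-1,-1,-1,0,-1,0,-1)$.

Thus $\pi$ is irreducible in all three cases. These labels are Weyl conjugate to $(-1,\dots,-1,k)$ with $k=-1,3,7$ respectively. For $k=3$, sort along the chain $7,6,5,4,3,1$. For $k=7$, do the same, then sort along $2,4,5,6,7$, then reflect in $\alpha_3$.

So $\pi$ is a constituent of a representation induced from the theta representation of $E_6$. That representation has no relevant orbit, because the induced nilpotent orbit has dimension $40+2\cdot27=94<100$. ∎

**Lemma 3.3.3.** *Fix $T\in Y_i(\mathbf Q)$. For almost all $p$, we have $W_w^i(\phi_0)=d_i(x_i)$.*

*Proof.* The value is a polynomial in $x_i$ with constant term $1$. By Lemma 3.3.2 it suffices to bound its degree. We use an averaging argument of the kind in [MW1].

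Let $K'$ be the conjugate of $G_i(\mathbf Z_p)$ whose root groups of degree $k$ have coordinates in $p^{-k}\mathbf Z_p$. Let $K'_+$ be its first congruence subgroup, and put $U'=U_i\cap K'$. Set
$$\phi'=\int_{U'}\psi_w(u)^{-1}u\phi_0\,du.$$
The part of $K'_+$ in degrees $\le0$ fixes $\phi_0$. By the Iwahori factorization, $\phi'$ is fixed by $K'_+$ and transforms by $\psi_w$ under $U'$.

So $\phi'|_{K'}$ lies in a representation of $G_i(\mathbf F_p)$ induced from the depth zero part of $\vartheta_p$. By the finite field forms of (T2) and (T3), it is supported on relevant orbits. For almost all $p$ these lie in the open cell, by Lemma 3.3.1. Hence $\phi'$ vanishes on $U_i$ outside $U_MU'$. It follows that $W_w^i(\phi_0)$ is a constant multiple of
$$\Lambda(\phi'(1))=\int_{U'}\Lambda(\phi_0(u))\psi_w(u)^{-1}du.$$

The exponent of $x_i$ in $\phi_0(u)$ is $\frac12\log_p\|u^{-1}v\|$. Here $v$ is a lowest weight vector of the adjoint representation of $E_7$, or of the vector representation of $D_7$. The degrees in these representations run from $-3$ to $3$ and from $-1$ to $1$. So on $U'$ the exponent is at most $3$ and $1$ respectively. These are the degrees of $d_1$ and $d_8$. ∎

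Enlarge $S$ so that Lemma 3.3.3 holds for one fixed $T$ for each $i$, with $\varphi_T$ integral. The relative Weyl group of $M$ in $G_i$ acts by
$$s_1(x_1,x_8)=(x_1^{-1},x_1^2x_8),\qquad s_8(x_1,x_8)=(x_1x_8,x_8^{-1}).$$
Let $\mathcal M$ be the intertwining operator on unramified principal series of $\mathrm{SL}_2$, normalized to preserve spherical vectors.

**Proposition 3.3.4.** *We have $|\chi(a,b)|=|a|^{-3/2}|b|^{-1/2}$, and $\chi/|\chi|$ has finite order. For all $T\in Y_i(\mathbf Q_p)$ and $g\in\widetilde G_i$, the function*
$$F_z(\sigma)=d_i(x_i)^{-1}W^i_w(\varphi(\sigma)^{-1}g\phi_0)$$
*is a Laurent polynomial in $x_1,x_8$ and satisfies $\mathcal MF_z=F_{s_iz}$.*

*Proof.* For generic $z$, the representations $I_i(z)$ and $I_i(s_iz)$ are irreducible and spherical with conjugate labels. So there is an isomorphism between them preserving $\phi_0$. By (3.3) it induces an isomorphism of principal series of $\mathrm{SL}_2$. Their normalized inducing characters must then be inverse to each other. Taking $i=1$ and $i=8$ gives the assertions on $\chi$.

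The induced isomorphism is $c(z)\mathcal M$ for a scalar $c(z)$. This scalar does not depend on $T$. Indeed, the element $r$ of Lemma 2.4.1(2) has $\nu_i(r)=1$, so it rescales the functionals at $z$ and at $s_iz$ by the same factor. At the operator of Lemma 3.3.3 we find $c(z)=d_i(x_i^{-1})/d_i(x_i)$. ∎

**Corollary 3.3.5.** *We have $|\Xi_0|=\delta_P^{1/2}|\varpi_1|^{-1/4}|\varpi_8|^{-1/2}$.*

*Proof.* Write $|\Xi_0|=|\varpi_1|^{c_1}|\varpi_5|^{c_5}|\varpi_8|^{c_8}$. The proposition and (2.2) give $c_1=-\frac14$ and $c_8=-\frac12$. The cocharacter $\varpi_8$ is central in $M$. It has weight $55$ on the determinant of $U_M\backslash U$ and weight $-29$ on $\delta_{\bar Q}^{1/2}$. So $2c_1+5c_5+2c_8=26$, and $c_5=\frac{11}2$. ∎

As a check on the normalizations, the cocharacter $\varpi_1$ gives the independent relation $4c_1+8c_5+2c_8=88-46$, which these values satisfy.

## 4. The unramified computation

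In this section we evaluate $W(T)=W(T;\phi_0)$ for $p\notin S$, and then determine the sign of $\chi$.

### 4.1. The local integral

Put $D_p=d_1(x_1)\,d_1(x_1x_8)\,d_8(x_8)\,d_8(x_1^2x_8)$.

**Theorem 4.1.1.** *Let $T\in Y(\mathbf Q_p)$ have separable characteristic polynomial $f\in\mathbf Z_p[y]$, and suppose $\mathbf Z_p[y]/(f)$ is a maximal order.*

1. *If $T$ preserves no self-dual lattice, then $W(T)=0$.*
2. *If $T\in J(\mathbf Z_p)$, then $W(T)=D_p$.*

Together with (3.2), this says that $h\mapsto W(T^h)$ is either zero or $D_p$ times a spherical section for $H$.

Let $\Phi\in C_c^\infty(\mathbf Q_p^2\setminus0)$ be invariant under $\mathbf Z_p^\times$. Put $\Phi_s(v)=\sum_n\Phi(p^nv)p^{-n(s+1)}$. Call $\Phi$ *self-dual* if $\mathcal M\Phi_s=\Phi_{-s}$.

**Lemma 4.1.2.** *A self-dual $\Phi$ supported in a lattice of volume less than one is zero. A self-dual $\Phi$ supported in $\mathbf Z_p^2$ is a multiple of the indicator function of the primitive vectors.*

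*Proof.* Put $\Phi^+(v)=\sum_{n\ge0}\Phi(p^{-n}v)$. Its Mellin transform is $(1-p^{-s-1})^{-1}\Phi_s$. The symplectic Fourier transform commutes with $\mathrm{SL}_2$ and fixes the indicator function of $\mathbf Z_p^2$. So self-duality says that $\Phi^+$ is its own Fourier transform. If $\Phi^+$ is supported in a lattice, it is therefore invariant under the dual lattice. Both assertions follow. ∎

*Proof of Theorem 4.1.1.* Expand $W(T^h)/D_p$ as a Laurent series in $x_1,x_8$, and let $\Phi(h)$ be its constant term. This function is locally constant on the dense open set where $T^h\in Y$. It is right invariant under $N_H(\mathbf Q_p)\mathbb T(\mathbf Z_p)$. By (3.2), the values $\Phi(ht)$ determine all the other coefficients.

*Step 1: support.* The exponents of $x_8$ and $x_1$ in $\phi_0(u\tilde g(T^h))$ are at least $\frac12\log_p\|\beta(T^h)\|$ and $\frac12\log_p\|\lambda(T^h)\|$. So $\Phi(h)\neq0$ forces $\beta(T^h)$ and $\lambda(T^h)$ to be integral.

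The first condition says that $h\xi$ lies in
$$I=\{v\in V:\langle T^kv,v\rangle\in\mathbf Z_p\text{ for all }k\ge0\}=\{v\in E:\mu v^2\in\mathfrak d^{-1}\}.$$
By maximality, $I$ is a fractional ideal on which the form is integral. So it lies in a self-dual lattice. After conjugating $T$, we may take that lattice to be $V(\mathbf Z_p)$. If $T\in J(\mathbf Z_p)$, then already $I=V(\mathbf Z_p)$.

Write $h\in H(\mathbf Z_p)\,(p^m,p^n)\,N_H(\mathbf Q_p)$. We have shown that $m\ge0$ on the support of $\Phi$. In an eigenbasis of $T$, the squares of the coordinates of $h\xi\wedge h\eta$ are linear functions of $\lambda(T^h)$. So $m+n$ is bounded below on the support.

*Step 2: self-duality.* Suppose $T^h\in Y_i$. We claim that $\sigma\mapsto\Phi(h\iota_i(\sigma))$ is self-dual as a function of the first column of $\sigma$.

Let $j$ be the other index. In $W(T^{h\iota_i(\sigma)})$, integrate first over $U_M\backslash U_i$, and then over the remaining root groups of $U$. A fixed power of $x_j$ arises from a compact set in the outer integral. By Lemma 2.4.1(1), that term is a finite linear combination of the functions $d_i(x_i)F_z(\sigma)$ of Proposition 3.3.4.

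The polynomial $D_p/d_i(x_i)$ is invariant under $s_i$ and congruent to $1$ modulo $x_j$. So the coefficient of $x_j^0$ in $W/D_p$ is a Laurent polynomial in $x_i$ that satisfies the functional equation of that proposition. The Mellin transform of $\Phi(h\iota_i(\cdot))$ is this polynomial when $i=8$, and its even part when $i=1$. The claim follows.

*Step 3: uniqueness.* Suppose $\Phi\neq0$. Choose $h$ in its support with $m$ minimal, and then with $n$ minimal. By local constancy we may assume $T^h\in Y_1\cap Y_8$.

On the coset $h\iota_8(\mathrm{SL}_2)$, minimality confines the support to a lattice of volume $p^{n-m}$. On $h\iota_1(\mathrm{SL}_2)$, it confines the support to a lattice of volume $p^{-n}$. Lemma 4.1.2 gives
$$0\le m\le n\le0.$$
So the minimal pair is $(0,0)$. By the second part of that lemma, $\Phi|_{H(\mathbf Z_p)}$ is almost everywhere right invariant under both groups $\iota_i(\mathrm{SL}_2(\mathbf Z_p))$. These groups and $\mathbb T(\mathbf Z_p)$ generate $H(\mathbf Z_p)$. Hence $\Phi$ equals a constant $c$ there.

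The indicator function $\Phi_0$ of $H(\mathbf Z_p)N_H(\mathbf Q_p)$ satisfies the same support bounds and is also self-dual on each coset. The difference $\Phi-c\Phi_0$ vanishes at $(0,0)$, so it is zero by the argument just given.

If $c\neq0$, then $I$ contains every primitive isotropic vector of $V(\mathbf Z_p)$. These span, so $I=V(\mathbf Z_p)$. This proves (1).

If $T$ is integral, then $V(\mathbf Z_p)$ is free over $\mathbf Z_p[T]$. The non-cyclic vectors modulo $p$ lie in at most five hyperplanes, which do not cover the quadric for large $p$. So $T^h\in Y(\mathbf Z_p)$ for some $h\in H(\mathbf Z_p)$. There $\tilde g(T^h)\in K_p$, and $c=\Lambda_p(v_0)=1$. This proves (2). ∎

### 4.2. The sign of $\chi$

For the Eisenstein series on $H$ to have a constant residue, we must remove the finite order part of $\chi$.

**Proposition 4.2.1.** *The character $\chi$ is trivial on $\mathbb T[2](\mathbf Q_v)$ for every place $v$.*

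*Proof.* It suffices to treat $t=(1,-1)$ and $t=(-1,1)$. We first identify $\tau(t)$.

Choose a rational $T_1$ that commutes with $t$, has distinct eigenvalues, and has $\xi$ and $\eta$ as cyclic vectors in the two eigenspaces of $t$. Then $\ell=0$, and $q_\lambda=-\beta\beta'$ is smooth along $Z_f$. So $w(T_1)$ is injective with isotropic image.

For $c\in\mathbf A^3$, put
$$w[c]=\sum_ju_j\otimes\Bigl(e_j+c_j\sum_kc_ke_k^*\Bigr).$$
Thus $w_0=w[c_0]$ with $c_0=(0,0,1)$. The diagonal $\mathrm{SL}_3$ fixing $w[0]$ acts linearly on $c$. It has Dynkin index two, so it lifts to the cover.

Let $\mathcal O$ be the henselization of $J$ at $T_1$. The triple $(\beta,\lambda,w)$ is defined over the ring $\mathcal O^t$ of invariants. So some $g'\in L'(\mathcal O^t)$ carries it to $(\beta_0,\lambda_0,w[c])$, where $c\in\mathcal O^3$ lists the coordinates of $\ell$ modulo $\beta$. The vector $c$ is odd under $t$, and $dc\neq0$ at $T_1$. After a constant change of bases,
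$$\tilde g(T)=s(c)\,\tilde g'(T),\tag{4.1}$$
where $s(c)\in\mathrm{SL}_3$ moves $c$ to $c_0$. Indeed, the two lifts differ by a section of $\mathcal K$ that extends to $\mathcal O$. Such a section is constant because $\mathcal O$ is henselian, and we absorb it in $\tilde g'$.

Let $h$ be a coroot of $\mathrm{SL}_3$ with $h(a)c_0=ac_0$. By (4.1), $\tau(t)=h(-1)$. We must show that $h(-1)$ fixes $\Lambda$ at each place.

The element $w[0]$ lies in a Levi subalgebra of $\mathfrak m$ of type $A_5$. Let $\omega$ be a cocharacter central in that Levi with $\omega(a^2)w[c]=w[ac]$. Lift $\omega(a^2)$ canonically, as a product of Steinberg's elements $\tilde h_\alpha(a^{2n})$. Then $h(a)\omega(a^{-2})$ fixes $w_0$, so it acts on $\Lambda$ by a Hecke character $\chi'(a)$. At $a=-1$ this element is $h(-1)$. It therefore suffices to show that $\chi'(p)>0$ for almost all $p$.

Apply Theorem 4.1.1 to $T_1+p^kZ$, where $Z$ is fixed and $dc(Z)\ne0$. By (4.1), the constant term of $W$ is $\Lambda_p(h(p^{-k})v_0)$, so this equals $1$ for $k\ge1$. Put $\Lambda_k=\Lambda_p\circ\omega(p^{-2k})$, a functional for $w[p^kc_0]$. Then $\Lambda_k(v_0)=\chi'(p)^k$.

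Let $N_\omega\subset M$ be the abelian unipotent radical on which $\omega$ has negative weight. We claim that for fixed $n\in N_\omega$ and $v\in\vartheta_p$, we have $\Lambda_k(nv)=\Lambda_k(v)$ for large $k$.

For $n\in N_\omega\cap U$ this holds because $\psi_{w[c]}(n)\to1$ as $c\to0$. An element $n\in N_\omega\cap L$ acts by $e_j^*\mapsto e_j^*+\sum_l b_{jl}e_l$, with $b$ alternating. Then $nw[c]=r_cw[c]$, where
$$r_c:u_l\longmapsto u_l+\Bigl(\sum_jc_jb_{jl}\Bigr)\sum_jc_ju_j.$$
The unipotent element $r_c^{-1}n$ fixes the functional for $w[c]$, and $r_c\to1$ as $c\to0$. This proves the claim.

By (T1), $\omega(p^{-2})$ acts on $(\vartheta_p)_{N_\omega}$ by a positive scalar. By the claim, that scalar is $\Lambda_{k+1}(v_0)/\Lambda_k(v_0)=\chi'(p)$ for large $k$. ∎

Twisting $\vartheta$ by Hecke characters $\omega_1\circ\varpi_1$ and $\omega_8\circ\varpi_8$ multiplies $\chi$ by $\omega_1(ab)^2\omega_8(a)^2$. A finite order Hecke character of $\mathbf Q$ that is trivial on $-1$ at every place is a square. So a finite order twist makes $\chi=|\chi|$.

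We make this twist from now on, and add its ramified primes to $S$. Theorem 4.1.1 still holds, with each $x_i$ multiplied by a root of unity. The product $D^S(z)=\prod_{p\notin S}D_p$ converges absolutely and is nonzero for $\mathrm{Re}\,z_1,\mathrm{Re}\,z_8>0$.

## 5. Fourier coefficients

We now unfold the Eisenstein series and prove the theorems of the introduction.

### 5.1. Arithmetic invariant theory

Let $E=\mathbf Q[y]/(f)$ be a quintic field. The map $T\mapsto\mu(T)$ identifies the $H(\mathbf Q)$-orbits with characteristic polynomial $f$ with the classes $\mu$ for which $(E,\mathrm{tr}\,\mu xx')\cong V$. Compare [Wo], [BG], [LP]. The stabilizers in $H(\mathbf Q)$ are trivial, because $E$ is a field.

The operator $T$ preserves a self-dual lattice at $p$ exactly when $\mu\mathfrak d_E$ is the square of an ideal at $p$. Let $\Sigma_E$ be the finite set of classes $\mu$ such that $\mu\mathfrak d_E$ is the square of an ideal and the form has signature $(3,2)$. Such a form is split at $\infty$ and at all odd primes, hence also at $2$. So it is isometric to $V$.

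**Lemma 5.1.1.**

1. *The set $\Sigma_E$ is nonempty.*
2. *The classes $\alpha$ with $E(\sqrt\alpha)/E$ unramified at all places form a group of order $|\mathrm{Cl}_E[2]|$, which acts freely on $\Sigma_E$.*
3. *If $\mathcal O_E=\mathbf Z[y]/(f)$, then exactly $2^{r_2}|\mathrm{Cl}_E^+[2]|$ elements $\mu\in\Sigma_E$ have $\mu f'(\theta)$ totally positive.*

*Proof.* By Hecke's theorem [He, Theorem 176], some $\mu\mathfrak d_E$ is the square of an ideal. The sign vectors of all such $\mu$ form an affine space over $\mathbf F_2$ that is stable under $-1$. Its dimension is at least $\lceil r_1/2\rceil$, by [AF]. We need a vector in it whose numbers of positive and negative entries differ by one.

This is automatic for $r_1=1$. For $r_1=3$ only two vectors fail. For $r_1=5$ the space contains an affine plane of even weight vectors, and no four distinct vectors of weights $0$ and $4$ sum to zero. So a vector of weight two occurs. This proves (1).

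Part (2) is class field theory.

In (3) we have $1/f'(\theta)\in\Sigma_E$. So we are counting totally positive $\alpha$ modulo squares with $(\alpha)=\mathfrak a^2$. Let $e$ be the index of the totally positive units in the unit group. The units contribute $2^{r_1+r_2}/e$ classes. The ideal class of $\mathfrak a$ takes $|\mathrm{Cl}_E^+[2]|\,e/2^{r_1}$ values. The product is as claimed. ∎

### 5.2. The Eisenstein series

Put $z_0=(\frac12,1)$. By (3.2), the function $h\mapsto W(T^h;\phi)$ transforms like a section of a principal series of $H$. At $z_0$ it is a density on $H/B$.

**Lemma 5.2.1.** *Let $f_S\in\mathbf Q_S[y]$ be a separable monic quintic. Let $c$ be any function on the finite set of $H(\mathbf Q_S)$-orbits with characteristic polynomial $f_S$. There is an entire smooth section $\phi_S^*$, supported on $\bar QP(\mathbf Q_S)$, with the following property. For each such $T$, the function $h\mapsto W(T^h;\phi_S^*)$ extends by zero from $\{T^h\in Y_1\}$ to a smooth section, whose integral at $z_0$ is $c(T)$. This section is zero when $c(T)=0$.*

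*Proof.* By linearity it suffices to treat one orbit. Choose $T_*\in Y_1(\mathbf Q_S)$ in it, and $v\in\vartheta_S$ with $\Lambda_S(v)=1$. Define a section supported on $\bar QNg(T_*)$ by
$$\phi^*_S(un\tilde g(T_*))=\alpha_1(u)\alpha_2(n)v,\qquad u\in U\cap N,\ n\in L\cap N.$$
Here $\alpha_1$ and $\alpha_2$ are smooth and compactly supported, and $\alpha_2\ge0$ is concentrated near $1$. Choose them so that $W(T_*;\phi^*_S)\neq0$.

By Proposition 2.2.2, $W(\cdot\,;\phi_S^*)$ is supported in a small compact neighborhood of $T_*$ modulo $B$. There it is $\alpha_2$ times a smooth function that does not depend on $\alpha_2$. So its integral is nonzero once the support of $\alpha_2$ is small enough. ∎

Let $\mathbf Z_S=\prod_{p\in S}\mathbf Z_p$. Fix a signature and an element $A_*\in\mathfrak g_{-1}(\mathbf Z_S)$ with maximal ring. Choose $f_S$ with real component $f_\infty$, and $g_*\in\prod_{p\in S}L(\mathbf Q_p)$ carrying $A_{f_S}$ to $A_*$ at these primes. Given $c$, put
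$$\phi=\delta_P(g_*)^{-1/2}\,\tilde g_*\phi_S^*\otimes\bigotimes_{p\notin S}\phi_0.$$
This section is fixed by a small compact open subgroup $C\subset L(\mathbf Z_S)$. Let $\mathcal U$ be a compact open subset of $CA_*$.

Right convolution by a test function $\alpha$ on $U(\mathbf Q_S)$ multiplies the $\psi_A$-coefficient at $g_A$ by $\hat\alpha(g_A^{-1}A)$. We use this to kill the coefficient unless $A$ lies in $\mathcal U$ and has the chosen signature, and to leave it unchanged otherwise.

Let $\mathcal E(z)$ be the Eisenstein series of the resulting section. It continues meromorphically; see [MW2], and [La], [Wa] for smooth sections. Its Laurent coefficients along a line through the domain of convergence are automorphic forms.

*Proof of Theorem 1.2.1.* We take $c$ supported on orbits for which $\mu\mathfrak d$ is the square of an ideal at the primes of $S$. Let $R(A)=\mathcal O_E$, with $A\in\mathcal U$ of the chosen signature. Choose a generator $\theta$ of $E$, with minimal polynomial $f$, and write $A=\gamma A_f$ with $\gamma\in L(\mathbf Q)$.

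For $\mathrm{Re}\,z_1,\mathrm{Re}\,z_8\gg0$, unfold the $\psi_{A_f}$-coefficient at $\gamma^{-1}g_A$. By the support of $\phi^*_S$, only the open cell contributes. Its $U$-orbits are indexed by $\mathbf P(V_4)\times\mathbf P(V_5)$. The term of $([\beta],[\lambda])$ contains the Fourier coefficient of $\vartheta$ attached to $A_f$ modulo $\beta$ and $\lambda$. By (T2) and (T3) at one prime, it vanishes unless the Gram form has rank at most one.

Since $f$ is irreducible, every $\beta\neq0$ is prime to $f$, and every rational $T$ with characteristic polynomial $f$ lies in $Y_1$. Proposition 2.2.2 gives
$$\delta_P(g_A)^{1/2}a_{\mathcal E(z)}(A)=\sum_{T\bmod H(\mathbf Q)}\ \sum_{h\in H(\mathbf Q)/B(\mathbf Q)}W(T^h;\gamma^{-1}g_A\phi).$$

At each place write $A=g_vA_{f_v}$, as follows.

- For $v\in S$, take $f_v$ from $f_S$, with $g_\infty=g_A$ and $(g_p)_{p\in S}\in Cg_*$.
- For $p\notin S$, the ring $\mathcal O_E\otimes\mathbf Z_p$ is monogenic because $p\ge5$. Take $f_p$ to define it, with $g_p\in L(\mathbf Z_p)$. For almost all $p$, take $f_p=f$ and $g_p=\gamma$.

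Let $\theta_v\in E\otimes\mathbf Q_v$ be the corresponding root of $f_v$, and let $T_v$ be the operator by which it acts on $V$. Proposition 2.5.1 and Corollary 3.3.5 give
$$W(T^h;\gamma^{-1}g_A\phi)=\zeta_A\,\delta_P(g_A)^{1/2}\,\varepsilon(\mu)\,W(T_S^h;\phi_S^*)\prod_{p\notin S}W(T_p^h).$$
Here $|\zeta_A|=1$, the factor $\zeta_A$ is independent of $T$, $h$ and $z$, and
$$\varepsilon(\mu)=\prod_v\bigl(\mu,\ f'(\theta)/f_v'(\theta_v)\bigr)_v^\epsilon.$$

By Theorem 4.1.1 and the choice of $c$, only $\mu\in\Sigma_E$ contribute. For these, the product of local integrals is $D^S(z)$ times a smooth section $F_\mu(h)$ for $H$. Its component at $p\notin S$ is the normalized spherical section for a self-dual lattice. Summing over $h$ gives an Eisenstein series $\mathcal E_\mu(z)$, and
$$a_{\mathcal E(z)}(A)=\zeta_AD^S(z)\sum_{\mu\in\Sigma_E}\varepsilon(\mu)\,\mathcal E_\mu(z).\tag{5.1}$$
This is a finite sum, so the identity continues meromorphically. ∎

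### 5.3. The class group

Let $\Theta$ be the coefficient of $s^{-2}$ in $\mathcal E((1+s)z_0)$. At $z_0$ the series $\mathcal E_\mu$ has its leading pole. The residue is a fixed nonzero constant times the integral of $F_\mu$ over $H(\mathbf A)/B(\mathbf A)$. All self-dual lattices at $p\notin S$ are conjugate, so this integral is $c(\mu)$, up to a fixed normalization. Also $D^S(z_0)\neq0$. After rescaling $\Theta$ by a constant, (5.1) gives
$$a_\Theta(A)=\zeta_A\sum_{\mu\in\Sigma_E}\varepsilon(\mu)\,c(\mu).\tag{5.2}$$
This holds when $A\in\mathcal U$ has the chosen signature. Otherwise the coefficient is zero.

*Proof of Theorem 1.1.1.* Fix a class $\mu_*$ over $\mathbf Q_S$ for which $\mu_*\mathfrak d$ is the square of an ideal at the primes of $S$. Consider the classes $\mu_*\alpha$ for which the quadratic character $\chi_\alpha=(\alpha,\cdot)$ is unramified at the primes above $S$ and trivial at infinity. On these put
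$$c(\mu_*\alpha)=\prod_{p\in S}\chi_\alpha\bigl(f_p'(\theta_p)\,\mathfrak d_p^{-1}\bigr)^\epsilon,$$
and put $c=0$ elsewhere. This function depends only on $f_S$ and $\mu_*$.

By Lemma 5.1.1(2), the classes $\mu\in\Sigma_E$ in the support of $c$ form either the empty set or one orbit of size $|\mathrm{Cl}_E[2]|$. Let $\mu$ and $\mu\alpha$ be two of them, so that $\chi_\alpha$ is unramified everywhere. The product formula removes $f'(\theta)$ from $\varepsilon(\mu\alpha)/\varepsilon(\mu)$. For $p\notin S$, the element $f_p'(\theta_p)$ generates the local different. Hence
$$\frac{\varepsilon(\mu\alpha)\,c(\mu\alpha)}{\varepsilon(\mu)\,c(\mu)}=\chi_\alpha(\mathfrak d_E)^\epsilon=1,$$
by Hecke's theorem. So all nonzero terms of (5.2) are equal, and $|a_\Theta(A)|$ is $0$ or $|\mathrm{Cl}_E[2]|$.

The elements of $\mathfrak g_{-1}(\mathbf Z_S)$ with maximal ring form finitely many $L(\mathbf Z_S)$-orbits, and hence a compact set. For each orbit, each signature and each of the finitely many $\mu_*$, fix $f_S$ and $\phi_S^*$. Take $C$ normal in $L(\mathbf Z_S)$ and small enough for all these sections, and put $\mathcal U=CA_*$. Then replace $(A_*,g_*,\mathcal U)$ by its translates under representatives of $L(\mathbf Z_S)/C$.

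This gives finitely many forms $\Theta_j$, each satisfying (1). Given $A$, choose a translate of $\mathcal U$ containing it. By Lemma 5.1.1(1) there is some $\mu\in\Sigma_E$. The form for which $\mu_*$ is the localization of $\mu$ has nonzero coefficient at $A$. This proves (2). ∎

*Proof of Theorem 1.1.2.* Take $A_*=A_{f_S}$ at the primes of $S$, with $f_S$ defining a maximal order there, and take $g_*=1$. Let $c(\mu)=2^{-r_2}$ when $\mu\mathfrak d$ is the square of an ideal at the primes of $S$ and $\mu f_\infty'(\theta_\infty)$ is positive at the real roots. Put $c=0$ elsewhere.

Let $A_f\in\mathcal U$. For $p\notin S$ we may take $\theta_p=\theta$. If $\mathcal U$ is small, then $f'(\theta)/f'_p(\theta_p)$ is a square for all $p\in S$. The real signs of $\mu$ are fixed on the support of $c$. So $\varepsilon(\mu)$ is constant there.

Since $g_{A_f}$ preserves the order of the real roots, $f'(\theta)$ and $f'_\infty(\theta_\infty)$ have the same signs. Now (5.2) and Lemma 5.1.1(3) give $|a_\Theta(A_f)|=|\mathrm{Cl}_E^+[2]|$.

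The monic quintics over $\mathbf Z_S$ that define maximal orders form a compact set. Cover the corresponding elements $A_f$ by finitely many disjoint sets $\mathcal U$. The sum of the resulting forms, over this cover and the three signatures, has the required coefficients. ∎

## References

[AF] J. V. Armitage and A. Fröhlich, *Classnumbers and unit signatures*, Mathematika 14 (1967).

[Bh] M. Bhargava, *Higher composition laws IV: The parametrization of quintic rings*, Ann. of Math. 167 (2008).

[BG] M. Bhargava and B. H. Gross, *Arithmetic invariant theory*, in Symmetry: Representation Theory and Its Applications, Birkhäuser, 2014.

[BK] A. Braverman and D. Kazhdan, *On the Schwartz space of the basic affine space*, Selecta Math. 5 (1999).

[BD] J.-L. Brylinski and P. Deligne, *Central extensions of reductive groups by $K_2$*, Publ. Math. IHÉS 94 (2001).

[Ca] G. Casnati, *Covers of algebraic varieties II. Covers of degree 5 and construction of surfaces*, J. Algebraic Geom. 5 (1996).

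[CS] W. Casselman and J. Shalika, *The unramified principal series of $p$-adic groups II*, Compositio Math. 41 (1980).

[CG] G. Chinta and P. Gunnells, *Weyl group multiple Dirichlet series constructed from quadratic characters*, Invent. Math. 167 (2007).

[CM] D. Collingwood and W. McGovern, *Nilpotent Orbits in Semisimple Lie Algebras*, Van Nostrand Reinhold, 1993.

[Ga] F. Gao, *Distinguished theta representations for certain covering groups*, Pacific J. Math. 290 (2017); arXiv:1602.01880.

[GLT] F. Gao, B. Liu and W.-Y. Tsai, *Quasi-admissible, raisable nilpotent orbits, and theta representations*.

[GGS1] R. Gomez, D. Gourevitch and S. Sahi, *Generalized and degenerate Whittaker models*, Compos. Math. 153 (2017).

[GGS2] R. Gomez, D. Gourevitch and S. Sahi, *Whittaker supports for representations of reductive groups*, Ann. Inst. Fourier 71 (2021); arXiv:1610.00284.

[He] E. Hecke, *Lectures on the Theory of Algebraic Numbers*, Springer, 1981.

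[JR] D. Jiang and S. Rallis, *Fourier coefficients of Eisenstein series of the exceptional group of type $G_2$*, Pacific J. Math. 181 (1997).

[KOW] E. Karasiewicz, E. Okada and R. Wang, *The stable wave front set of theta representations*, arXiv:2411.02073.

[La] E. Lapid, *A remark on Eisenstein series*, in Eisenstein Series and Applications, Birkhäuser, 2008.

[LP] S. Leslie and A. Pollack, *Modular forms of half-integral weight on exceptional groups*, arXiv:2205.15391.

[LS] H. Y. Loke and G. Savin, *Modular forms on non-linear double covers of algebraic groups*, Trans. Amer. Math. Soc. 362 (2010).

[MW1] C. Mœglin and J.-L. Waldspurger, *Modèles de Whittaker dégénérés pour des groupes $p$-adiques*, Math. Z. 196 (1987).

[MW2] C. Mœglin and J.-L. Waldspurger, *Spectral Decomposition and Eisenstein Series*, Cambridge University Press, 1995.

[Pa] S. P. Patel, *A theorem of Mœglin and Waldspurger for covering groups*, Pacific J. Math. 273 (2015).

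[Ro] M. Rost, *Chow groups with coefficients*, Doc. Math. 1 (1996).

[SK] M. Sato and T. Kimura, *A classification of irreducible prehomogeneous vector spaces and their relative invariants*, Nagoya Math. J. 65 (1977).

[Sa] G. Savin, *On unramified representations of covering groups*, J. Reine Angew. Math. 566 (2004).

[Wa] N. Wallach, *Dependence on parameters of CW globalizations of families of Harish-Chandra modules and the meromorphic continuation of $C^\infty$ Eisenstein series*, arXiv:1902.01871.

[Wo] M. M. Wood, *Parametrization of ideal classes in rings associated to binary forms*, J. Reine Angew. Math. 689 (2014).

[WY] D. Wright and A. Yukie, *Prehomogeneous vector spaces and field extensions*, Invent. Math. 110 (1992).
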